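\documentclass[11pt]{article}
\usepackage{amsthm, amssymb, amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}[section]

\newcommand\Cm{\mathbb{C}}
\newcommand\Dm{\mathbb{D}}
\newcommand\Rm{\mathbb{R}}
\newcommand\Sm{\mathbb{S}}
\newcommand\Tm{\mathbb{T}}
\newcommand\Zm{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cR{\mathcal{R}}
\newcommand\cU{\mathcal{U}}
\newcommand\dd{\mathrm{d}}

\title{A closed range characterization of the boundary distance functions of simple surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the boundary distance functions of simple Riemannian surfaces. To any function $d$ on a product of two circles which satisfies the evident smoothness and twist conditions, we attach an explicit singular integral operator. In the Euclidean case, its kernel generates the Helgason-Ludwig moment conditions. We prove that $d$ comes from a simple metric if and only if this operator has closed range, in $C^\infty$ or equivalently in $L^2$. No symmetry, analyticity or closeness to a model is assumed. The surface and its metric are constructed from the kernel of the operator.
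\end{abstract}

\section{Introduction}

Travel time tomography seeks the geometry of a medium from the times that waves take to cross it. Mathematically, one considers a compact connected Riemannian surface $(M,g)$ which is \emph{simple}: its boundary is strictly convex, all geodesics reach the boundary, and there are no conjugate points. Such an $M$ is a disk, see \cite[Ch.~3]{PSU}. The data is the boundary distance function
\[
d_g(x,y)=\inf\{\mathrm{length}_g(c):\ c \text{ joins } x \text{ to } y \text{ in } M\},\qquad x,y\in\partial M.
\]
Pestov and Uhlmann \cite{PU05} proved that $d_g$ determines $g$ up to an isometry fixing the boundary, answering a question of Michel \cite{Michel} in dimension two. We are concerned with the corresponding existence question.

\begin{problem}\label{pb}
Give necessary and sufficient conditions for a function on a product of two circles to be the boundary distance function of a simple Riemannian metric.
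\end{problem}

The linearized problem is well understood. The range of the X-ray transform $I_0$ on a simple surface was described in \cite{PU04}. On the Euclidean disk, Mishra, Monard and Zou \cite{MMZ}, extending \cite{Monard}, prove that a family of singularly weighted normal operators are isomorphisms of the space of functions smooth up to the boundary. They deduce that the range is cut out, in $C^\infty$, by moment conditions against explicit test functions. Nonlinear range characterizations are known for the non-Abelian X-ray transform \cite{BP} and for the Dirichlet-to-Neumann map of a surface \cite{HM}.

Less is known about Problem \ref{pb} itself. Rotationally symmetric data are covered by the Herglotz-Wiechert formula \cite[Ch.~2]{PSU}. If Finsler metrics are allowed, then Crofton's formula produces a metric from the data \cite{Arc}, and every small perturbation of a simple distance function is realized \cite{BI}. The Riemannian problem is overdetermined, and to our knowledge it has remained open, even near the Euclidean disk.

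In the present article we solve Problem \ref{pb}. As in \cite{MMZ}, we work in $C^\infty$ up to the boundary of the space of geodesics, where invertibility makes the range closed and moment conditions then describe it. The argument has two parts. First, we observe that the test functions of \cite{MMZ} solve an equation $BF=0$ which makes sense for any candidate $d$, and that on a simple surface the $C^\infty$-invertibility of $I_0$ forces $B$ to have closed range (Theorem \ref{thm:nec}). Second, we assume only that $B$ has closed range, and we build the surface (Theorem \ref{thm:suf}). Its points are zero sets of solutions of $BF=0$, and these solutions are obtained by checking moment conditions.

Several ideas are borrowed. Recovering a surface as a space of holomorphic disks attached to its space of geodesics is the method of LeBrun and Mason for Zoll metrics \cite{LM02,LM10}. The associated complex surface was studied for simple metrics in \cite{BP,BMP}. Our criterion is modeled on the equivalence between closed range of $\bar\partial_b$ and embeddability for strictly pseudoconvex three-dimensional CR manifolds, see \cite{Kohn,BE}. In contrast with \cite{LM02,LM10}, no ambient complex surface is given here, and our proof does not construct one globally. The closed range hypothesis replaces it, both for deforming the disks and for passing to limits.

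\section{Statement of the main results}

\subsection{Preliminaries}

Let $\Sm=\Rm/2\pi\Zm$ and $\Tm=\Sm\times\Sm$, and let $\Dm$ be the closed unit disk. A boundary distance function determines arclength on the boundary. After scaling, we may therefore assume that the boundary is $\Sm$, parameterized by arclength.

Let $d\colon\Tm\to\Rm$ be continuous, symmetric, zero on the diagonal and smooth off it. We call $d$ \emph{admissible} if
\begin{equation}\label{eq:angle}
\partial_xd(x,y)=-\cos\varphi(x,y),\qquad x<y<x+2\pi,
\end{equation}
for some $\varphi\in C^\infty(\Rm^2)$ satisfying
\[
\varphi(x,x)=0,\qquad \partial_y\varphi>0,\qquad \varphi(x,y+2\pi)=\varphi(x-2\pi,y)=\varphi(x,y)+\pi .
\]
For a simple metric, $d_g$ is admissible, $\varphi$ being the angle at $x$ between the boundary and the geodesic to $y$. Off the diagonal, $\partial_y\varphi>0$ because there are no conjugate points. Near the diagonal, $\varphi$ is the angle of the smooth nonzero vector $\exp_x^{-1}(y)/(y-x)$, and $2\partial_y\varphi(x,x)$ is the curvature of the boundary.

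Fix an admissible $d$ and set $\zeta=e^{2i\varphi}$. The map $(x,y)\mapsto(x,\zeta(x,y))$ identifies $\Tm$ with the boundary of $\Sigma:=\Sm\times\Dm$. Let $N$ be the projection onto negative powers of $\zeta$:
\begin{equation}\label{eq:N}
NF(x,y)=\sum_{k\ge1}\frac{\zeta(x,y)^{-k}}{\pi}\int_\Sm F(x,y')\,\zeta(x,y')^k\,\partial_y\varphi(x,y')\,\dd y'.
\end{equation}
Its kernel $\cH$ in $C^\infty(\Tm)$ consists of the boundary values of smooth functions on $\Sigma$ which are holomorphic in $\zeta$. We identify such functions with their extensions. Our object of study is the operator
\[
B:=N|_{\cE}\colon\cE\to C^\infty(\Tm),\qquad \cE:=\{F\in C^\infty(\Tm):\ F(x,y)=F(y,x)\}.
\]
Its kernel $\cA:=\cE\cap\cH$ is an algebra, and its range is denoted by $\cR$.

\subsection{Main results}

\begin{theorem}\label{thm:nec}
If $d$ is the boundary distance function of a simple surface, then $\cR$ is closed in $C^\infty(\Tm)$.
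\end{theorem}

\begin{theorem}\label{thm:suf}
If $d$ is admissible and $\cR$ is closed in $C^\infty(\Tm)$, then there is a smooth simple surface $(M,g)$ with $\partial M=\Sm$ and $d_g=d$.
\end{theorem}

The surface is defined in Section \ref{sec:outline} in terms of $\cA$, and its metric is given by \eqref{eq:metric}. By \cite{PU05}, it is the only simple surface with this data.

\subsection{Consequences of Theorems \ref{thm:nec} and \ref{thm:suf}}

\subsubsection{Range characterization}

The operator $B$ extends to a bounded operator from the space $L^2_{\rm sym}$ of symmetric square integrable functions to $L^2(\Tm)$. The answer to Problem \ref{pb} can then be stated as a spectral gap.

\begin{theorem}\label{thm:range}
For a function $d\colon\Tm\to\Rm$, the following are equivalent.

(a) $d=d_g$ for a simple surface whose boundary is $\Sm$, parameterized by arclength.

(b) $d$ is admissible and $B\colon\cE\to C^\infty(\Tm)$ has closed range.

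(c) $d$ is admissible and $0$ is an isolated point of the spectrum of $B^*B$ on $L^2_{\rm sym}$.
\end{theorem}

\subsubsection{Moment conditions}

For the Euclidean disk, $d_0=|e^{ix}-e^{iy}|$ and $\zeta=e^{i(y-x)}$. The fan-beam coordinates of \cite{MMZ} are given by $x=\beta$, $y=\beta+\pi+2\alpha$, and $\cE$ is the space called $C^\infty_{\alpha,+,+}$ there. Up to constants, the functions $\mu^{-1}\psi^0_{n,k}$ of \cite{MMZ} are
\[
e^{-ik(x+y)}\,\frac{e^{i(n+1)x}-e^{i(n+1)y}}{e^{ix}-e^{iy}},\qquad n\ge0,\quad k\in\Zm.
\]
Hence $\cA$ is spanned by those with $k\le0$. Those with $k<0$, together with their conjugates, give the moment conditions of \cite[Theorem 4]{MMZ}. Closedness of $\cR$ says that approximate solutions of $BF=0$ are close to exact ones. In this sense, $d$ is Riemannian precisely when the moment conditions persist.

\begin{remark}
Closedness can fail arbitrarily near $d_0$. Let $d=d_0-\epsilon\chi$, where $0\le\chi\in\cE$ is nonzero and supported near $(0,\pi/2)$ and $(\pi/2,0)$. For small $\epsilon>0$, $d$ is admissible, and $\cos x$, $\sin x$ are $1$-Lipschitz for $d$. If $d=d_g$, their $1$-Lipschitz extensions give a map $M\to\Rm^2$ with Jacobian at most $1$ whose image contains $\Dm$. Thus $M$ has area at least $\pi$. But by Santal\'o's formula, this area is
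\[
\frac1{2\pi}\int_\Tm d\,\partial_x\partial_yd=\pi-\frac\epsilon\pi\int_\Tm\chi\,\partial_x\partial_yd_0+O(\epsilon^2)<\pi .
\]
\end{remark}

\subsubsection*{Outline}

Section \ref{sec:prelim} describes the space of chords, gives a parametrix for $B$, and derives Theorem \ref{thm:range} from the other two. Theorem \ref{thm:nec} is proved in Section \ref{sec:nec}. Theorem \ref{thm:suf} is reduced to five lemmas in Section \ref{sec:outline}, and these are proved in Section \ref{sec:lemmas}.

\section{The space of chords and some auxiliary operators}\label{sec:prelim}

\subsection{The M\"obius band of chords}

Let $\Lambda$ be the set of unordered pairs $\{x,y\}$. It is a M\"obius band whose edge is the diagonal. Near the edge we use the coordinates $x+y$ and $\delta=(x-y)^2\ge0$, so that $\cE=C^\infty(\Lambda)$ by Whitney's theorem on even functions. Allowing small negative values of $\delta$ gives an open band $\widehat\Lambda\supset\Lambda$.

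The Liouville form is
\[
\omega=\sin\varphi\ \dd x\wedge\dd\varphi,
\]
equal to $\partial_x\partial_yd\ \dd x\wedge\dd y$ for $x<y<x+2\pi$. Its coefficient $\sin\varphi\,\partial_y\varphi$ is antisymmetric on $\Rm^2$ and vanishes exactly to first order on the diagonal. So $\omega$ descends to a smooth nowhere vanishing $2$-form on $\Lambda$, defined up to sign.

For $F_1,F_2\in\cA$ we have $\dd F_1\wedge\dd F_2=j\,\dd x\wedge\dd\zeta$ with $j\in\cH$. By symmetry, $j$ vanishes on the diagonal $\{\zeta=1\}$. Since $\sin^2\varphi=-(\zeta-1)^2/4\zeta$, it follows that
\begin{equation}\label{eq:Q}
\Big(\frac{\dd F_1\wedge\dd F_2}{\omega}\Big)^2=16\,\zeta^3\Big(\frac{j}{\zeta-1}\Big)^2\in\cA .
\end{equation}

\subsection{A parametrix for $B$}

Let $N_0$ be the projection onto negative frequencies in $y$. Comparing Cauchy kernels gives $N=N_0+R$, where
\begin{equation}\label{eq:R}
RF(x,y)=\int_\Sm r(x,y,y')F(x,y')\,\dd y',\qquad r=\frac{i}{2\pi}\,\partial_{y'}\log\frac{\zeta(x,y')-\zeta(x,y)}{e^{iy'}-e^{iy}}\in C^\infty .
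\end{equation}
In particular $N$ is bounded on every Sobolev space. Let $\tau F(x,y)=F(y,x)$, and write $N'=\tau N\tau$, and similarly $N_0'$, $R'$. The operators $RR'$ and $R'R$ have smooth kernels. So does $[R,N_0']$, whose kernel is a Cauchy kernel in $(x,x')$ times $r(x,y,y')-r(x',y,y')$, and so does $[N_0,R']$. Hence $[N,N']$ is smoothing. With $P:=(1+\tau)(1-\frac12N')$, expanding the products gives, on symmetric functions,
\begin{equation}\label{eq:param}
B=BPB+K,\qquad\text{where } K=-\tfrac12N[N,N'] \text{ is smoothing.}
\end{equation}

\begin{lemma}\label{lem:reg}
Suppose $\cR$ is closed, and let $F$ be a symmetric distribution. Then $KF\in\cR$. If $NF$ is smooth, then $NF\in\cR$.
\end{lemma}

\begin{proof}
Approximate $F$ by $F_j\in\cE$. Then $KF_j=B(1-PB)F_j\in\cR$ converges to $KF$ in $C^\infty$. The second claim follows from $NF=BP(NF)+KF$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range}]
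Theorems \ref{thm:nec} and \ref{thm:suf} give (a)$\iff$(b). The spectral condition in (c) means that $B$ has closed range on $L^2_{\rm sym}$.

Assume (b). If (c) fails, there are unit vectors $F_j\in L^2_{\rm sym}$, orthogonal to the kernel, with $BF_j\to0$. Then $F_j\to0$ weakly, so $KF_j\to0$ in $C^\infty$. By Lemma \ref{lem:reg} and the open mapping theorem, $KF_j=BF_j'$ with $F'_j\to0$ in $\cE$. By \eqref{eq:param}, $F_j-PBF_j-F_j'$ lies in the kernel. This forces $F_j\to0$, a contradiction.

Assume (c). Let $B^+$ be a bounded right inverse of $B$ on its $L^2$ range, which contains the $C^\infty$ closure $\overline\cR$. On the Fr\'echet space $\overline\cR$ we have $BP=1-KB^+$, and $KB^+$ is compact. By the Riesz-Schwartz theorem, $BP(\overline\cR)$ is closed and of finite codimension in $\overline\cR$. It is contained in $\cR$, so $\cR$ is closed.
\end{proof}

\subsection{A Riemann-Hilbert problem}

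For a smooth closed Jordan domain $O\subset\Cm$, let $A^\infty(O)$ be the space of smooth functions on $O$ which are holomorphic inside. Let $\lambda$ be a smooth nowhere vanishing function on $\partial\Dm$ with winding number one. Then $\lambda(t)\in\Rm_+tE(t)^2$ for some zero-free $E\in A^\infty(\Dm)$. For $G\in A^\infty(\Dm)$,
\begin{equation}\label{eq:RH}
G^2/\lambda\ge0\ \text{ on }\partial\Dm\quad\iff\quad G(t)=(v+\bar vt)E(t)\ \text{ for some } v\in\Cm,
\end{equation}
because the left side says that $G/E=t\,\overline{G/E}$. If $v\neq0$, then $G$ has exactly one zero, which is simple and lies on $\partial\Dm$.

\section{Closed range on simple surfaces - Proof of Theorem \ref{thm:nec}}\label{sec:nec}

Let $X$ be the geodesic vector field on the unit circle bundle $SM$, let $X_\perp$ be the horizontal field orthogonal to it, and let $\mathcal S$ be the scattering relation on $\partial SM$. We expand functions on $SM$ in fiberwise Fourier series, $u=\sum u_k$, and set $\Pi_-u=\sum_{k<0}u_k$. We call $u$ \emph{holomorphic} if $\Pi_-u=0$. Recall that $X=\eta_++\eta_-$ and $X_\perp=-i(\eta_+-\eta_-)$, where $\eta_\pm$ shifts the degree by $\pm1$. We use the following facts on simple surfaces, see also \cite{PSU}.
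\begin{enumerate}
\item[(i)] Every $\mathcal S$-invariant $F\in C^\infty(\partial SM)$ extends to a unique $F^\sharp\in C^\infty(SM)$ with $XF^\sharp=0$ \cite{PU05}. The extension is continuous, by the closed graph theorem.
\item[(ii)] $I_0$ is injective on $C^\infty(M)$ \cite{Muk}.
\item[(iii)] Let $u^f$ be the odd part of the solution of $Xu=-f$ which vanishes on outgoing vectors. Then $Wf:=(X_\perp u^f)_0$ extends to a continuous map $L^2(M)\to C^\infty(M)$ \cite{PU04}.
\item[(iv)] If $f$ is a smooth function (resp.\ one-form) on $M$, then $Xb=f$ has a smooth odd (resp.\ even) holomorphic solution \cite{SU,PSU12}.
\end{enumerate}
The coordinates $(x,\zeta)$ identify even functions on $\partial SM$ with functions on $\Tm$. Then $\mathcal S$ becomes $\tau$, and $\Pi_-$ becomes $N$.

Let $\theta$ be the fiber angle in isothermal coordinates. Since $X\theta$ is a one-form, (iv) gives an even holomorphic $b$ such that $\xi=e^{i\theta+b}$ satisfies $X\xi=0$. Multiplication by $\xi$ is a bijection from even holomorphic functions to odd ones.

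Suppose $F_j\in\cE$ and $BF_j\to0$. All limits are in $C^\infty$ unless stated otherwise. It suffices to find $a_j\in\cA$ with $F_j-a_j\to0$, for then $B$ is a topological embedding of $\cE/\cA$. Put
\[
U_j=\Pi_-(\xi F_j^\sharp),\qquad f_j=XU_j=-X(\xi F_j^\sharp-U_j).
\]
The first expression for $f_j$ has degrees $\le0$ and the second has degrees $\ge0$. So $f_j=\eta_+(U_j)_{-1}$ is a function on $M$. On $\partial SM$ we have $U_j=\Pi_-(\xi BF_j)\to0$, and therefore $I_0f_j\to0$.

We claim that $f_j\to0$. (On disks of constant curvature, this is what the isomorphism property of \cite{Monard,MMZ} provides.) The function $U_j+u^{f_j}$ is constant along geodesics, and $u^{f_j}$ is $\mathcal S$-odd on $\partial SM$. Hence
\[
U_j+u^{f_j}=\tfrac12(U_j+U_j\circ\mathcal S)^\sharp\to0 .
\]
Applying $X_\perp$ and taking the zero mode gives $Wf_j-if_j\to0$. If $\|f_j\|_{L^2}$ were bounded below along a subsequence, then by (iii) a further subsequence of $f_j/\|f_j\|_{L^2}$ would converge to a nonzero smooth element of $\ker I_0$, contradicting (ii). So $f_j\to0$ in $L^2$, and by (iii) also in $C^\infty$.

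By (iv) and the open mapping theorem, $f_j=Xb_j$ with $b_j\to0$ odd and holomorphic. Then $\xi^{-1}(\xi F_j^\sharp-U_j+b_j)$ is even, holomorphic and constant along geodesics. Its boundary value $a_j$ lies in $\cA$, and $F_j-a_j=\xi^{-1}(U_j-b_j)|_{\partial SM}\to0$. \qed

\section{Construction of the surface - Proof of Theorem \ref{thm:suf}}

Throughout this section, $d$ is admissible and $\cR$ is closed.

\subsection{Outline of the proof: pencils of chords}\label{sec:outline}

A point of the surface will be represented by the set of chords through it. The candidates are the following smooth embedded circles in $\Lambda$, oriented by increasing $y$:
\[
\Gamma_{x_0}=\{\{x_0,y\}:y\in\Sm\},\qquad \Gamma^h=\{\{x,y\}:h(x)+h(y)=0\}.
\]
Here $h\colon\Sm\to\partial\Dm$ is an orientation-preserving diffeomorphism. The curve $\Gamma_{x_0}$ is quadratically tangent to the edge at one point. The curve $\Gamma^h$ avoids the edge, and is the graph $y=\phi(x)$ of a smooth involution without fixed points. Every such involution occurs: lift it so that $x<\phi(x)<x+2\pi$, and take $h=e^{i(x+\phi(x))/2}$. For $\Gamma_{x_0}$ we set $\phi\equiv x_0$. In both cases, let
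\[
\ell_\phi(x,\zeta)=1-\zeta/\zeta(x,\phi(x))\in\cH .
\]
A \emph{defining function} is an element $f\in\cA$ of the form
\[
f=\ell_\phi U\quad(\text{for }\Gamma^h),\qquad f=(1-e^{i(x-x_0)})\,\ell_\phi U\quad(\text{for }\Gamma_{x_0}),
\]
where $U\in\cH$ has no zeros in $\Sigma$. We call a candidate $\Gamma$ a \emph{pencil} if it has a defining function, and some $w\in\cA$ restricts to an orientation-preserving diffeomorphism $\Gamma\to\partial\Dm$. Pencils of the form $\Gamma^h$ are called \emph{interior}.

\begin{lemma}\label{lem:face}
Every $\Gamma_{x_0}$ is a pencil, and one can take $w(x_0,\zeta)=\zeta$.
\end{lemma}

The next lemma shows that an interior pencil bounds a disk to which all of $\cA$ extends. We regard functions on $\Gamma^h$ as functions $q(x)$ with $q\circ\phi=q$.

\begin{lemma}\label{lem:restr}
Suppose $\Gamma=\Gamma^h$ has a defining function $f$.

(a) A function $q\in C^\infty(\Gamma)$ lies in $\cA|_\Gamma$ if and only if $N\big[(q(x)-q(y))/f\big]\in\cR$.

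(b) If $w\in\cA$ maps $\Gamma$ diffeomorphically onto the boundary of a Jordan domain $O$, then $\cA|_\Gamma=\{G\circ w:G\in A^\infty(O)\}$.

(c) An interior pencil other than $\Gamma$ has at most one point in common with $\Gamma$.
\end{lemma}

We give the set of pencils the $C^\infty$ topology of curves in $\widehat\Lambda$.

\begin{lemma}\label{lem:manifold}
The pencils form a smooth surface with boundary, and $x\mapsto\Gamma_x$ is a diffeomorphism onto its boundary. Differentiation identifies the tangent plane at $\Gamma$ with a two-dimensional space of normal fields along $\Gamma$. Each nonzero field in this space has exactly one zero.
\end{lemma}

\begin{lemma}\label{lem:compact}
The set of pencils is compact.
\end{lemma}

Let $M$ be the connected component containing the boundary. For $v\in T_\Gamma M$, define
\begin{equation}\label{eq:metric}
|v|_g=\frac12\int_\Gamma|\iota_v\omega| .
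\end{equation}
This is Crofton's formula. For a general family of curves it would only give a Finsler norm, as in \cite{Arc}.

\begin{lemma}\label{lem:riem}
Each $\Gamma\in M$ has a parameter $\theta\in\Rm/\pi\Zm$, and $T_\Gamma M$ has linear coordinates $(v_1,v_2)$, such that
\[
\iota_v\omega=\pm(v_1\cos\theta+v_2\sin\theta)\,\dd\theta\quad\text{on }\Gamma .
\]
Locally these can be chosen to depend smoothly on $\Gamma$. Thus $|v|_g^2=v_1^2+v_2^2$ is a smooth Riemannian metric on $M$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:suf}]
Fix $x\in\Sm$. For an interior pencil $\Gamma\in M$, with $\phi$ lifted as above, set
\[
r_x(\Gamma)=\frac12\int_x^{\phi(x)}\int_{\phi(a)}^{x+2\pi}\partial_a\partial_bd(a,b)\,\dd b\,\dd a .
\]
As $\Gamma\to\Gamma_y$ with $x<y<x+2\pi$, the domain of integration tends to $(x,y)\times(y,x+2\pi)$, and $r_x\to d(x,y)$. As $\Gamma\to\Gamma_x$, its area tends to zero. So $r_x$ is continuous on $M$, with boundary values $d(x,\cdot)$.

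Let $\theta_x$ be the parameter of the chord $\{x,\phi(x)\}\in\Gamma$. Since $\phi(\phi(x))=x+2\pi$, differentiating $r_x$ produces no endpoint term, and Lemma \ref{lem:riem} gives
\[
\dd r_x(v)=\pm\frac12\int_{\theta_x}^{\theta_x+\pi}(v_1\cos\theta+v_2\sin\theta)\,\dd\theta=\pm(v_2\cos\theta_x-v_1\sin\theta_x).
\]
Thus $|\nabla r_x|_g=1$, which implies $d_g\ge d$. Moreover, the normal field $\nabla r_x$ vanishes at $\theta_x$, so $y=\phi(x)$ is constant along each gradient line of $r_x$.

A maximal gradient line in the interior has finite length, so it converges to $\partial M$ at both ends. The limiting pencils contain $\{x,y\}$, and $r_x$ increases along the line. Hence the line runs from $\Gamma_x$ to $\Gamma_y$ and has length $d(x,y)$. Every $y\ne x$ occurs, because $\Gamma\mapsto\phi(x)$ maps the connected interior of $M$ onto a dense connected subset of $\Sm\setminus\{x\}$. This proves $d_g=d$.

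It remains to check that $g$ is simple. Every unit vector at an interior point is $\pm\nabla r_x$ for some $x$. So every geodesic through an interior point is a minimizing chord between boundary points. By \eqref{eq:angle} and the first variation formula, the chord from $x$ to $y$ leaves the boundary at the angle $\varphi(x,y)\in(0,\pi)$. Its endpoint is a diffeomorphic function of this angle, and it exits transversally, so its endpoints are not conjugate. Being minimizing, it has no other conjugate pairs.

Finally, let $\kappa$ be the curvature of $\partial M$ at $x$, and let $y\downarrow x$. Along the chord, the distance to $\partial M$ vanishes at both ends, has initial derivative $\sin\varphi$, and has second derivative $-\kappa+o(1)$. Therefore $\kappa=2\partial_y\varphi(x,x)>0$.
\end{proof}

\subsection{Proofs of intermediate lemmas}\label{sec:lemmas}

\paragraph{Defining functions.}
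Put $\rho=h(x)+h(y)$ for $\Gamma^h$, and $\rho=(1-e^{i(x-x_0)})(1-e^{i(y-x_0)})$ for $\Gamma_{x_0}$. If $f$ is a defining function, then $f/\rho$ is smooth, symmetric and nowhere zero, with winding number zero in $y$. Hence $f=\rho e^{-s}$ with $s\in\cE$. This has two consequences. First,
\begin{equation}\label{eq:cousin}
\rho e^{-s}\text{ is a defining function of }\Gamma^h\quad\iff\quad Bs=N\log(\rho/\ell_\phi).
\end{equation}
(The logarithm is defined up to a function of $x$, which $N$ annihilates.) Second, $\dd f\neq0$ along the curve, as a one-form on $\Lambda$, and
\begin{equation}\label{eq:phase}
f^2/\lambda\ge0\quad\text{on }\Lambda,
\end{equation}
where $\lambda=h(x)h(y)e^{-2s}$ or $\lambda=e^{i(x+y-2x_0)}e^{-2s}$ respectively. In both cases $\lambda$ has winding number one along every candidate curve.

\begin{proof}[Proof of Lemma \ref{lem:face}]
Take $x_0=0$ and write $\ell=\ell_\phi$. With principal branches, $\sigma=\log(1-e^{iy})-\log\ell$ is smooth on $\Tm$. The symmetric $L^2$ function $F=\log(1-e^{ix})+\log(1-e^{iy})$ satisfies $NF=N\sigma$. By Lemma \ref{lem:reg}, $\sigma-s\in\cH$ for some $s\in\cE$. With $U=e^{\sigma-s}$, we obtain the defining function
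\[
f=(1-e^{ix})(1-e^{iy})e^{-s}=(1-e^{ix})\,\ell\, U .
\]

Next let $q(y)=\zeta(0,y)$ and $s_0=q(x)+q(y)-1\in\cE$. The smooth function $(q(y)-1)/\ell$ equals $-1$ at $x=0$. Therefore
\[
s_0=q(x)-\ell+f\sigma_1,\qquad\text{with }\sigma_1\in C^\infty(\Tm).
\]
Define the symmetric distribution $1/f:=e^s\sum_{m,n\ge0}e^{imx+iny}$. The distribution $(y+i0)^{-1}$ is only multiplied by a smooth factor under an increasing change of variable fixing $0$. Hence $1/f$ is also the limit, as $\epsilon\downarrow0$, of the functions
\[
U^{-1}(1+\epsilon-e^{ix})^{-1}(\ell+\epsilon)^{-1}\in\cH .
\]
It follows that $N(s_0/f)=N\sigma_1$ is smooth. By Lemma \ref{lem:reg}, $\sigma_1-s_1\in\cH$ for some $s_1\in\cE$. Then $w=s_0-fs_1$ belongs to $\cA$, and $w(0,y)=q(y)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:restr}]
(a) The symmetric extensions of $q$ are the functions
\[
\tfrac12(q(x)+q(y))+fs=q(x)+f\Big(s-\frac{q(x)-q(y)}{2f}\Big),\qquad s\in\cE .
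\]
For smooth $u$, we have $fu\in\cH$ if and only if $u\in\cH$. This gives (a). In particular, $\cA|_\Gamma$ is closed in $C^\infty(\Gamma)$.

(b) Polynomials are dense in $A^\infty(O)$, so (a) gives one inclusion. For the other, let $F\in\cA$ and write $F\,\dd w\wedge\dd f=a\,\dd x\wedge\dd\zeta$ with $a\in\cH$. The reflection $\tau$ preserves this form and $f$, and it reverses the orientation of $\Tm$. Therefore
\[
\int_{\Tm\cap\{|f|>\epsilon\}}\frac af\,\dd x\wedge\dd\zeta=0 .
\]
For fixed $x$, the function $a/f$ has at most one pole in $\Dm$, which is simple and lies on $\partial\Dm$. As $\epsilon\to0$, the integral in $\zeta$ tends, uniformly in $x$, to $\pi i$ times the residue. Since $a=F(w_xf_\zeta-w_\zeta f_x)$, this residue is $F\,\frac{\dd}{\dd x}w(x,\phi(x))$. Hence $\oint_\Gamma F\,\dd w=0$. Applying this to $Fw^n$ for all $n\ge0$ shows that $F\circ(w|_\Gamma)^{-1}$ extends to an element of $A^\infty(O)$.

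(c) By (b) and \eqref{eq:phase}, the restriction of $f$ to the other pencil solves \eqref{eq:RH}. So it has exactly one zero, unless the two curves coincide.
\end{proof}

\paragraph{Deformation of pencils.}

\begin{proof}[Proof of Lemma \ref{lem:manifold}]
Let $\Gamma$ be a pencil with functions $f,w$, extended smoothly to $\widehat\Lambda$. Set $\Phi=(w,f)$, with values in $\Cm^2$, whose coordinates we call $(w,c)$.

\emph{Step 1: a family of disks.} Since $\dd w\wedge\dd f\neq0$ along $\Gamma$, the map $\Phi$ embeds a neighborhood of $\Gamma$ in $\widehat\Lambda$ as a totally real surface. The disk $t\mapsto(t,0)$ is attached to this surface. By \eqref{eq:phase}, the linearized boundary condition has the triangular form
\[
\dot c\in\Rm\,t^{1/2}E(t),\qquad \dot w-m(t)\dot c\in\Rm\,it,
\]
with $m$ smooth and $E$ as in \eqref{eq:RH}. By Fourier series, both scalar problems are surjective, with kernels of dimensions $2$ and $3$.

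We apply the implicit function theorem in H\"older spaces and boundary regularity, as in \cite{For,Oh,LM02}. Up to reparameterization, the nearby attached disks form a two-parameter family, smooth up to the boundary. They are graphs
\[
c=p_z(w),\quad w\in O_z,\qquad\text{with}\quad O_0=\Dm,\quad p_0=0,\quad \partial_vp_z|_{z=0}=(v+\bar vw)E(w).
\]
Here $z$ ranges over a small disk $\cU$ about $0\in\Cm$, and $\partial_v$ is the real derivative in the direction $v$. We extend $p_z(w)$ to a smooth function on $\cU\times\Cm$ with $p_0\equiv0$. Let $\Gamma(z)\subset\widehat\Lambda$ be the boundary curve of the disk $z$. Its normal variations at $z=0$ have exactly one zero.

Every pencil close to $\Gamma$ bounds an attached disk close to the original one, and so is some $\Gamma(z)$. For interior pencils this follows from Lemma \ref{lem:restr}(b). For $\Gamma_x$, the disk is $\Phi(\{x\}\times\Dm)$.

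If $\Gamma$ is interior, we set $\varrho\equiv1$. If $\Gamma=\Gamma_{x_0}$, let $\varrho(z)$ be the minimum of the edge coordinate $\delta$ on $\Gamma(z)$. This minimum is nondegenerate, so $\varrho$ is smooth. Also $\dd\varrho(0)\ne0$, since the normal variations have no common zero. For $x$ near $x_0$ we have $\Gamma_x=\Gamma(z(x))$, where $z(x)$ is an immersed curve in $\{\varrho=0\}$. So these two curves coincide near $0$. No $\Gamma(z)$ with $\varrho(z)<0$ is a pencil. It remains to show that $\Gamma(z)$ is an interior pencil whenever $z$ is small and $\varrho(z)>0$.

\emph{Step 2: an approximate defining function.} Let $z$ be small with $\varrho(z)\neq0$, and set
\[
\tilde f=f-p_z(w)\in C^\infty(\Sigma).
\]
We claim that for each $x$, the function $\tilde f(x,\cdot)$ has at most one zero in $\Dm$, and that its real differential there is invertible. This property is open in $C^1(\Dm)$. It is therefore inherited from $f$ if $\Gamma$ is interior, or if $\Gamma=\Gamma_{x_0}$ and $x$ stays away from $x_0$. For $x$ near $x_0$ we have
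\[
\frac{\tilde f(x,\zeta)}{|z(x)-z|}=\frac{(p_{z(x)}-p_z)(w(x,\zeta))}{|z(x)-z|}.
\]
When $z$ and $x-x_0$ are small, this is uniformly $C^1$-close to $(v+\bar v\zeta)E(\zeta)$ for some $|v|=1$. The claim follows.

The curves $\Gamma(z)$ and $\Gamma_x$ must intersect, since both generate the fundamental group of the M\"obius band. So $\tilde f(x,\cdot)$ does have a zero, and it lies on $\partial\Dm$. Thus the zero set of $\tilde f$ in $\Sigma$ is exactly the preimage of $\Gamma(z)$ in $\Tm$. It is a symmetric graph $y=\phi_z(x)$, and it is smooth because $\partial_y\tilde f\ne0$ on it. If $\varrho(z)<0$, the involution $\phi_z$ has a fixed point and is not the identity, so it reverses orientation. If $\varrho(z)>0$, it has no fixed point, so $\Gamma(z)$ is of the form $\Gamma^h$. We now assume $\varrho(z)>0$.

\emph{Step 3: the moment conditions.} Let $\cE_\Sigma$ be the space of smooth functions on $\Sigma$ with symmetric boundary values. We seek $u\in\cE_\Sigma$ such that
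\begin{equation}\label{eq:dbar}
\partial_{\bar\zeta}u=\eta:=\frac{\partial_{\bar\zeta}\tilde f}{\tilde f}=-\frac{(\partial_{\bar w}p_z)(w)}{f-p_z(w)}\,\overline{w_\zeta}.
\end{equation}
The function $\partial_{\bar w}p_z$ vanishes on $O_z$, hence to infinite order at $\partial O_z$. By Step 2, $|\tilde f|$ is bounded below by a positive multiple of $\mathrm{dist}(w,\partial O_z)$. So $\eta$ is smooth on $\Sigma$. Let $\chi_\epsilon$ be standard cutoffs, equal to $0$ near $O_z$ and to $1$ at distance $\ge\epsilon$ from $O_z$. The same bounds give $\chi_\epsilon(w)\eta\to\eta$ in $C^\infty(\Sigma)$.

The space $\partial_{\bar\zeta}\cE_\Sigma$ is closed. Indeed, if $\mathcal C$ is the solid Cauchy transform in $\zeta$, a function $\eta'$ belongs to it exactly when $N(\mathcal C\eta'|_\Tm)\in\cR$. By the Hahn-Banach theorem, it suffices to show that $\Omega(\chi_\epsilon(w)\eta)=0$ for every continuous functional $\Omega$ on $C^\infty(\Sigma)$ which annihilates $\partial_{\bar\zeta}\cE_\Sigma$.

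Define distributions on $\Cm^2$, supported in $\Phi(\Sigma)$, by
\[
T_1(\psi)=\Omega\big((\psi\circ\Phi)\,\overline{w_\zeta}\big),\qquad T_2(\psi)=\Omega\big((\psi\circ\Phi)\,\overline{f_\zeta}\big).
\]
Since $\psi\circ\Phi\in\cE_\Sigma$, we have $\partial_{\bar w}T_1+\partial_{\bar c}T_2=0$. We argue as in Ehrenpreis' proof of Hartogs' theorem \cite[\S2.3]{Hor}. The convolution $T$ of $T_1$ with $1/(\pi c)$ in the variable $c$ satisfies $\partial_{\bar c}T=T_1$ and $\partial_{\bar w}T=-T_2$. It is holomorphic off $\Phi(\Sigma)$ and vanishes for large $|w|$. So it vanishes on the unbounded component of $\Cm^2\setminus\Phi(\Sigma)$.

The set $Y=\{(w,p_z(w)):w\notin O_z\}$ is connected and unbounded, and by Step 2 it avoids $\Phi(\Sigma)$. Hence it avoids the compact support of $T$. The function
\[
\psi(w,c)=-\frac{\chi_\epsilon(w)\,\partial_{\bar w}p_z(w)}{c-p_z(w)}
\]
is smooth, and holomorphic in $c$, outside a closed subset of $Y$. Therefore
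\[
\Omega(\chi_\epsilon(w)\eta)=T_1(\psi)=-T(\partial_{\bar c}\psi)=0 .
\]

So \eqref{eq:dbar} has a solution, and $\tilde fe^{-u}\in\cA$ is a defining function of $\Gamma(z)$. By Lemma \ref{lem:restr}(b), the Riemann map of $O_z$, composed with $w$, is the restriction of an element of $\cA$. Thus $\Gamma(z)$ is a pencil. The charts $z$ are smoothly compatible, since they are immersions into the space of curves.
\end{proof}

\paragraph{Compactness.}
The use of outer functions below follows the treatment of unimodular functions in \cite{PK}.

\begin{proof}[Proof of Lemma \ref{lem:compact}]
\emph{Step 1: a uniform estimate.} Let $F_k=e^{ikx}+e^{iky}$ for $k\ge1$. By \eqref{eq:R}, $BF_k=R(e^{iky})$ is $O(k^{-\infty})$ in every $C^m$ norm. By the open mapping theorem, there are $a_k\in\cA$ with
\[
\varepsilon_k:=\|F_k-a_k\|_{C^1(\Tm)}=O(k^{-\infty}).
\]
For an interior pencil, let $Z(x)=w(x,\phi(x))$, which is a covering $\Sm\to\partial\Dm$ of degree two. For $G\in A^\infty(\Dm)$, Lemma \ref{lem:restr}(b) and Cauchy's theorem give $\oint_\Gamma G(w)\,\dd a_k=0$. Hence
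\[
2ik\int_\Sm G(Z)e^{ikx}\,\dd x=\int_\Sm G(Z)\,\frac{\dd}{\dd x}\big[(F_k-a_k)(x,\phi(x))\big]\,\dd x .
\]
Since $\phi'>0$ and $Z\circ\phi=Z$, this yields
\begin{equation}\label{eq:apriori}
\Big|\int_\Sm G(Z(x))\,e^{ikx}\,\dd x\Big|\le\varepsilon_k\,\|G\circ Z\|_{L^1(\Sm)},\qquad k\ge1 .
\end{equation}

\emph{Step 2: the limit map.} It suffices to consider a sequence of interior pencils $\Gamma_j$. By Lemma \ref{lem:restr}(b) we may compose each $Z_j$ with an automorphism of $\Dm$. Moving the conformal barycenter to $0$, we may assume $\int Z_j\,\dd x=0$.

Write $Z_j=e^{2ix}\,\overline{o_j}/o_j$, where $o_j$ is a zero-free element of $A^\infty(\Dm)$ in the variable $e^{ix}$, with $\|o_j\|_{L^2}=1$. Taking Fourier coefficients in $e^{2ix}\overline{o_j}=Z_jo_j$ gives
\[
\overline{\hat o_j(n+2)}=\sum_{l\ge0}\hat Z_j(-n-l)\,\hat o_j(l).
\]
By \eqref{eq:apriori}, this is $O(n^{-\infty})$ uniformly in $j$. Along a subsequence, $o_j\to o\not\equiv0$ in $A^\infty(\Dm)$. Then $Z_j\to Z:=e^{2ix}\bar o/o$ smoothly on the open set $\{o\ne0\}\subset\Sm$, which has full measure.

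The limit $Z$ satisfies \eqref{eq:apriori} and has mean zero. Its derivative is a measure of mass at most $4\pi$, which is absolutely continuous by \eqref{eq:apriori} and the F. and M. Riesz theorem. So $Z$ extends to a continuous monotone map of degree $m\in\{1,2\}$.

By Zygmund's theorem on conjugates of continuous functions, $Z=e^{imx}\,\overline{o_*}/o_*$ with $o_*$ and $1/o_*$ in the Hardy space $H^2$. The computation above shows that $o_*$ is smooth, and it has no zeros because $1/o_*\in H^2$. Thus $Z$ is smooth. The holomorphic function $q=o/o_*$ satisfies $q=e^{i(2-m)x}\bar q$. Hence $o$ has no zero on $\Sm$ if $m=2$, and exactly one zero $x_0$ if $m=1$.

\emph{Step 3: $Z'$ does not vanish.} Fix $x_1\in\Sm$ and rotate so that $Z(x_1)=1$. Take $G(w)=((1+w)/2)^n$ in \eqref{eq:apriori} and let $n\to\infty$. The indicator of $\{Z=1\}$ then has rapidly decaying negative Fourier coefficients. Being real, it agrees almost everywhere with a smooth function. Since $Z$ is not constant, $\{Z=1\}$ has measure zero.

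Suppose $Z'(x_1)=0$, and take $G_\epsilon(w)=(1+\epsilon-w)^{-2/3}$. Then $\operatorname{Re}G_\epsilon\ge\frac12|G_\epsilon|$, and $\|G_\epsilon\circ Z\|_{L^1}\to\infty$ as $\epsilon\downarrow0$. So the functions $G_\epsilon\circ Z$, normalized in $L^1$, have a nonzero weak limit point, which is a measure supported on $\{Z=1\}$. By \eqref{eq:apriori} and the F. and M. Riesz theorem, this measure is absolutely continuous. This is a contradiction.

\emph{Step 4: the case $m=2$.} Here $Z_j\to Z$ in $C^\infty(\Sm)$. We have $\Gamma_j=\Gamma^{h_j}$, where the square roots $h_j=\sqrt{Z_j}$ converge to a diffeomorphism $h$. We use \eqref{eq:cousin}, the closedness of $\cR$ and the open mapping theorem. They show that $\Gamma^h$ has a defining function $\rho e^{-s}$, and that the $\Gamma_j$ have defining functions $\rho_je^{-s_j}$ with $s_j\to s$. Lemma \ref{lem:restr}(a), applied to $Z_j=h_j^2$, gives
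\[
N\big[(h_j(x)-h_j(y))e^{s_j}\big]\in\cR .
\]
This passes to the limit, so $Z\in\cA|_{\Gamma^h}$. Thus $\Gamma^h=\lim\Gamma_j$ is a pencil.

\emph{Step 5: the case $m=1$.} The argument of $Z_j$ increases by $2\pi$ on each of the two arcs between $x$ and $\phi_j(x)$. The argument of $Z$ increases by less than $2\pi$ on every closed arc avoiding $x_0$. Hence $\phi_j\to x_0$ locally uniformly on $\Sm\setminus\{x_0\}$.

Fix an arc $[a,b]$ avoiding $x_0$, and consider the family $\Gamma(z)$ around $\Gamma_{x_0}$ from the previous proof. A nonzero normal variation has only one zero, so $z\mapsto(\phi_z(a),\phi_z(b))$ is a diffeomorphism onto a neighborhood of $(x_0,x_0)$. Choose $z_j\to0$ such that $\phi_{z_j}$ and $\phi_j$ agree at $a$ and $b$. We have $\phi_j(a)<\phi_j(b)$ in a coordinate near $x_0$. On the other hand, $\phi_z$ is constant or decreasing on $[a,b]$ when $\varrho(z)\le0$. So $\varrho(z_j)>0$, and $\Gamma(z_j)$ is an interior pencil. By Lemma \ref{lem:restr}(c), $\Gamma_j=\Gamma(z_j)\to\Gamma_{x_0}$.
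\end{proof}

\paragraph{The metric is Riemannian.}

\begin{proof}[Proof of Lemma \ref{lem:riem}]
We work in a chart from the proof of Lemma \ref{lem:manifold}, over $\{\varrho\ge0\}$. By \eqref{eq:Q}, the function $Q=(\dd w\wedge\dd f/\omega)^2$ lies in $\cA$. So it extends holomorphically to each $O_z$, smoothly in $z$. Differentiating the relation $f=p_z(w)$ along the family gives
\begin{equation}\label{eq:quad}
(\iota_v\omega)^2=\frac{(\partial_vp_z)^2}{Q}\,\dd w^2\qquad\text{on }\Gamma(z).
\end{equation}
For $v\ne0$ and small $z$, the function $\partial_vp_z$ has exactly one zero, which is simple and lies on $\partial O_z$. The left side of \eqref{eq:quad} is nonnegative. At $z=0$, and hence for small $z$, the argument principle then shows that $Q$ has three zeros in $O_z$, none on $\partial O_z$. We will show that they coincide.

Let $M_3\subset M$ be the set of $z$ for which $Q$, as a function of $(z,w)$, vanishes to order three at some point over $z$. This set is closed. It does not depend on the chart, because by \eqref{eq:quad} a change of chart multiplies $Q$ by a smooth nonvanishing factor on the open disks.

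Choose $r<1$ such that the zeros of $Q$ at $z=0$ lie in $|w|<r$. The map $v\mapsto v+\bar vw$ is invertible for $|w|<1$. So after shrinking $\cU$, the map $(z,w)\mapsto(w,p_z(w))$ is a diffeomorphism from $\cU\times\{|w|<r\}$ onto an open subset of $\Cm^2$.

In these coordinates, $Q$ is holomorphic where $\varrho>0$. To see this, parameterize the disks conformally by $t\in\Dm$, and write
\[
\dd Q\wedge\dd w\wedge\dd c=\Delta\ \dd z\wedge\dd\bar z\wedge\dd t .
\]
The coefficient $\Delta$ is holomorphic in $t$. It vanishes for $|t|=1$, where all three functions factor through the surface $\Lambda$. Hence $\Delta=0$.

\emph{$M_3$ contains a neighborhood of each boundary point.} In a chart at $\Gamma_{x_0}$, the hypersurface $\{\varrho=0\}$ is parameterized by $(x,\zeta)$. On it, \eqref{eq:Q} shows that $Q$ is $\zeta^3$ times a nonvanishing function. Since $\dd w\wedge\dd f\ne0$ there, $\partial_w$ acts on boundary values of holomorphic functions as a smooth combination of $\partial_x$ and $\partial_\zeta$. Thus $Q$, $Q_w$ and $Q_{ww}$ vanish on the arc $\{\varrho=0,\ \zeta=0\}$, while $Q_{www}(0,0)\ne0$.

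By the implicit function theorem, $\{Q_{ww}=0\}$ is, near the origin, a smooth graph over a half-disk in $\{\varrho\ge0\}$. Its interior is a connected complex curve, and its boundary contains a piece of that arc. The holomorphic functions $Q$ and $Q_w$ vanish on this piece, hence on the whole curve. So $Q$ vanishes to order three along the curve.

\emph{$M_3=M$.} In an interior chart, the points where $Q$ vanishes to order three form a complex analytic set. This set projects properly and injectively to $\cU$. If its image has an interior point, it contains an irreducible curve. The normalization of that curve maps properly and locally injectively to $\cU$, so by invariance of domain it maps onto $\cU$. Hence the interior of $M_3$ is nonempty, open and closed in the connected interior of $M$, and $M_3=M$.

The triple zero depends smoothly on $z$, being the mean of the zeros of $Q$. Choose the conformal parameter $t$ so that it lies at $t=0$, and write $t=e^{2i\theta}$ on the boundary. If $e^{2i\theta_v}$ is the zero of $\partial_vp_z$, then \eqref{eq:quad} becomes
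\[
(\iota_v\omega)^2=H(t)\,(t-e^{2i\theta_v})^2\,\frac{\dd t^2}{t^3}=16\,e^{2i\theta_v}H(t)\,\sin^2(\theta-\theta_v)\,\dd\theta^2,
\]
with $H\in A^\infty(\Dm)$ zero-free. The function $e^{2i\theta_v}H$ is real on $\partial\Dm$, hence constant. So $\iota_v\omega$ is a nonzero multiple of $\sin(\theta-\theta_v)\,\dd\theta$. It depends linearly on $v$, and the lemma follows.
\end{proof}

\end{document}
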